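\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,array,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
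\newcommand{\fD}{\mathfrak D}
\newcommand{\ff}{\mathsf f}
\newcommand{\sg}{\mathsf g}
\newcommand{\vv}{\mathsf v}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Res}{Res}
\title{Minimal surfaces of finite total curvature as singularity models of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine which minimal surfaces arise as singularity models for the mean curvature flow of closed immersed surfaces in $\bR^3$. Every complete, oriented, non-flat minimal surface of finite total curvature is the Type II blow-up of such a flow at the scale of its maximal curvature, and the flow can be chosen to have bounded mean curvature. Conversely, finite total curvature is necessary. We make no assumption of symmetry, stability or non-degeneracy, and none on the genus or the ends.
\end{abstract}
\tableofcontents

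\section{Introduction}
At the parabolic scale, a singularity of mean curvature flow is described by a shrinker, due to Huisken \cite{Hui90}. A Type II singularity carries further geometry at smaller scales. For surfaces, Ilmanen \cite{Ilm95} showed that along suitable times the curvature concentrates only at isolated points of the shrinker. Buzano--Nguyen \cite{BN26} recently proved that the concentrated curvature is carried entirely by complete minimal surfaces of finite total curvature. This leaves the question of which minimal surfaces actually occur.

For closed \emph{embedded} surfaces in $\bR^3$ none does, by the multiplicity one theorem of Bamler--Kleiner \cite{BK23}. In other settings, the known constructions use particular, highly symmetric models. Vel\'azquez \cite{Vel94} used smoothings of the Simons cones, while Neves \cite{Nev07}, Wood \cite{Woo24} and Stolarski--Su \cite{SS26a} obtained Lawlor necks and related special Lagrangians. There are infinite-time examples due to Su--Tsai--Wood \cite{STW24} and Chen--Sun \cite{CS23}. By contrast, whole classes of shrinkers are known to occur, by Lee--Zhao \cite{LZ24} and Chen--Lee--Sun--Zhao \cite{CLSZ26}. Our starting point is the linear theory of Ghosh \cite{Gho26}, one aim of which is to construct Type II singularities from asymptotically conical minimal submanifolds \cite[\S 3.4]{Gho26}.

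\paragraph{Realisation theorems}
We answer the question for immersed surfaces in $\bR^3$ (Theorems \ref{thm_main} and \ref{thm_iff}):
\begin{quote}\emph{A complete, oriented, non-flat minimal surface immersed in $\bR^3$ is a blow-up limit of the mean curvature flow of a closed oriented surface if and only if it has finite total curvature.}\end{quote}
The flows we construct have a single singular point, an exact polynomial blow-up rate, and bounded mean curvature. If the ends of the model are embedded, the closed surface has the same genus as the model. For example, Costa's surface arises from a torus, and the Jorge--Meeks $k$-noids arise from spheres. For comparison, the mean curvature must blow up for closed embedded surfaces by Li--Wang \cite{LW19}. It can stay bounded in higher dimensions by Stolarski \cite{Sto23} and Stolarski--Su \cite{SS26b}.

\paragraph{Method}
We do not glue in the given surface $X$ directly. We first write it as a limit of minimal surfaces $Y_s$, $s\downarrow0$, which have additional ends, no decaying Jacobi fields, and no logarithmically growing ends. We then find a flow close to $s^mY_s$, where $s=T-t$. The degeneration of $Y_s$ costs a fixed power of $s$ in each estimate, and taking $m$ large overcomes this.

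Several ingredients come from earlier work. Matching a minimal model to polynomial solutions of the linearised equation on its cone goes back to Vel\'azquez. The inner model problem $i\xi-J$, for $J$ the Jacobi operator, is what Ghosh calls the degenerate normal operator. Since our model degenerates, we need a quantitative estimate for it (Lemma \ref{lem_resolvent}) and do not use the theorems of \cite{Gho26}. A non-local operator like that of Lemma \ref{lem_source} appears in the work of D\'avila--del Pino--Wei \cite{DPW20} on harmonic map flow. We solve the period problem as in Alarc\'on--Forstneri\v c--L\'opez \cite{AFL21}, and we study Jacobi fields on the compactified surface as in Montiel--Ros \cite{MR91}.

\paragraph{Outline of the paper}
\S\ref{sec_background} contains background material, and \S\ref{sec_examples} explains the difficulties informally. In \S\ref{sec_family} we construct the family $Y_s$, and in \S\ref{sec_approx} we turn it into an approximate closed flow. In \S\ref{sec_models} we solve the model problems on $Y_s$ and on its tangent cone at infinity, and deduce a right inverse for the linearised flow (Theorem \ref{thm_linear}). The main theorems are proved in \S\ref{sec_main}.

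\paragraph{Limitations and future work}
\begin{itemize}
\item We treat only unbranched models in $\bR^3$. Higher codimension would need a replacement for the spinor representation in \S\ref{sec_family}.
\item The density of the singularity and the exponent $m$ are far from optimal. We do not determine the slowest rate at which a given model can form.
\item The initial surfaces are specially prepared, and we make no claim of stability.
\end{itemize}

\subsection*{Notation}
\begin{center}
\begin{tabular}{p{0.19\linewidth}p{0.72\linewidth}}
$N,\ A,\ H,\ J$ & unit normal, second fundamental form, mean curvature, and $\Delta+|A|^2$\\
$X,\ Y_s$ & the given minimal surface and the approximating family\\
$E,\ \Pi_e,\ d_e$ & the set of ends of $Y_s$, and the limit plane and multiplicity of $e\in E$\\
$\cC_e,\ r$ & the $d_e$-fold cover of $\Pi_e$ branched at $0$, and its radial coordinate\\
$d,\ m,\ \mu,\ \ep$ & a common multiple of the $d_e$, a large multiple of $d$, $m/d$, and $s^m$\\
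$\sigma,\ z$ & the weights $(\ep^2+|F|^2)^{1/2}$ and $(s+|F|^2)^{1/2}$, for $F$ the position vector\\
$C,\ C'$ & constants which are independent of $m$, and which may depend on $m$\\
$f\lesssim g$ & the inequality $f\le C'z^{-C}g$
\end{tabular}
\end{center}

\section{Background}\label{sec_background}
\subsection{Blow-up limits}
Surfaces are connected, oriented and immersed. We use the sign convention $\Delta F=HN$. A family $F_t$ is a mean curvature flow if its normal velocity is $H$.

\begin{defn}\label{defn_limit}
A surface $X:M\to\bR^3$ is a \emph{blow-up limit} of a flow $F:S\times[0,T)\to\bR^3$ if there are $t_i\to T$, $\lambda_i\to\infty$, $x_i\in\bR^3$ and embeddings $\iota_i:M_i\to S$ of an exhaustion of $M$, such that $\lambda_i(F_{t_i}\circ\iota_i-x_i)\to X$ in $C^\infty_{\rm loc}$.
\end{defn}

\subsection{Minimal surfaces of finite total curvature}
Define $\Theta:\bC^2\to\bC^3$ by $\Theta(a,b)=(a^2-b^2,\,i(a^2+b^2),\,2ab)$. Its image is the null cone of the complex bilinear product. For $\psi\neq0$, the derivative $d\Theta_\psi$ is an isomorphism onto $\Theta(\psi)^\perp$. We identify $[\psi]\in\bP^1$ with the oriented unit normal to the real and imaginary parts of $\Theta(\psi)$.

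We recall the following from \cite{Oss86,JM83}. A complete minimal surface with $\int|A|^2<\infty$ is a conformal immersion of a compact Riemann surface $\Sigma$ minus points $p_1,\dots,p_k$, of the form
\begin{equation}\label{eq_weier}
X=\Re\int\Phi,\qquad \Phi=\Theta(\psi)\,\omega,\qquad N=[\psi].
\end{equation}
Here $\psi$ is a nowhere vanishing holomorphic section of $L\oplus L$ for a line bundle $L$. The meromorphic section $\omega$ of $K_\Sigma\otimes L^{-2}$ has no zeros, and has a pole of order $d_i+1\geq2$ at $p_i$. The end $p_i$ is a $d_i$-sheeted graph over its \emph{limit plane} $N(p_i)^\perp$, and $d_i$ is its \emph{multiplicity}. The residues of $\Phi$ are real. By monotonicity, the area in any ball of radius $R$ is at most $\pi R^2\sum d_i$.

\subsection{Jacobi fields}
Fix a smooth conformal metric on $\Sigma$, and put $\cJ=\Delta_\Sigma+|dN|_\Sigma^2$. Then $Ju\,dV=\cJ u\,dV_\Sigma$, so the Jacobi equation depends only on the Gauss map. We say that $u$ has \emph{order at most $\nu$} at a point if $u=O(|\zeta|^{-\nu})$ in a coordinate $\zeta$ centred there. Bounded Jacobi fields extend smoothly over punctures. Those of order at most $\nu$ at a given finite set form a finite-dimensional space.

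\begin{lem}\label{lem_variation}
Let $E\subset\Sigma$ be finite and non-empty, and let $Y=\Re\int\Theta(\psi)\omega$, where $\psi,\omega$ are meromorphic with no zeros or poles outside $E$. If $\varphi$ is a meromorphic section of $L\oplus L$ with poles in $E$, $c\in\bR^3$, and
\begin{equation}\label{eq_W}
W=c+\Re\int d\Theta_\psi(\varphi)\,\omega
\end{equation}
is single-valued, then $W\cdot N$ is a Jacobi field. Every Jacobi field of order at most $\nu$ on $E$ arises in this way. The pole orders of $\varphi$ can be bounded in terms of $\nu$, the genus, and the orders of $\psi$ and $\omega$ on $E$.
\end{lem}
\begin{proof}
The variation \eqref{eq_W} is harmonic and preserves conformality to first order, which proves the first claim. Conversely, let $u$ be a Jacobi field. The variation $W=uN+2\Re(\xi Y_\zeta)$ preserves conformality to first order if and only if
\[
\xi_{\bar\zeta}=-u\,(N_{\bar\zeta}\cdot Y_{\bar\zeta})/|Y_\zeta|^2 .
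\]
For $n$ large in terms of the listed data, the right side is a bounded form with values in $T\Sigma(nE)$, and $H^1(T\Sigma(nE))=0$. So there is a solution $\xi$ of order at most $n$. As the mean curvature also vanishes to first order, $W$ is harmonic. Thus $2\pa W$ is meromorphic, has poles of bounded order, and takes values in $\Theta(\psi)^\perp=\operatorname{im}d\Theta_\psi$.
\end{proof}

\begin{rem}\label{rem_linear}
Near a point of $E$ we have $W\cdot N=\sum_j|\zeta|^j(T_j+T_j'\log|\zeta|)$, where $j$ is bounded below and $T_j,T_j'$ are trigonometric polynomials in $\arg\zeta$. Hence having order at most $\nu$, growing logarithmically, or tending to zero each amounts to finitely many linear conditions on $(\varphi,c)$.
\end{rem}

\subsection{Standard estimates}
On the flat cylinder $\bR\times S^1\ni(\tau,\theta)$, the Laplacian has, for each $\nu\notin\mathbb Z$, a fundamental solution in $e^{\nu\tau}L^1$, by separation of variables. Therefore, for compactly supported $u$,
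\begin{equation}\label{eq_cyl}
\sup e^{-\nu\tau}|u|\le C\sup e^{-\nu\tau}|\Delta u| .
\end{equation}
We use the parabolic $L^p$, Schauder and Sobolev estimates of \cite{LSU68}. On a $d$-fold cover of the plane, the substitution $\theta\mapsto\theta/d$ turns the heat equation into a uniformly parabolic equation in divergence form. So Gaussian bounds \cite{Aro67} and the De Giorgi--Nash estimate hold across the vertex.

\section{Motivating examples}\label{sec_examples}
This section is heuristic and is not used in the proofs. Let $s$ be the time remaining until the singularity, and consider the surfaces $\ep(s)X$.

\subsection{Enneper's surface}
The end is a three-sheeted graph with leading term a multiple of $\ep^{1/3}\Re x^{2/3}$. If $\ep=s^{3j}$, the coefficient is a polynomial in $s$. Adding finitely many multiples of $r^{2l}\Re x^{2/3}$ then gives an exact solution of the heat equation. This is the behaviour we want on every end.

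\subsection{The catenoid}
The ends are the graphs of $\pm(\ep\log 2r-\ep\log\ep)$ to leading order. For $\ep=s^m$ the second term contains $s^m\log s$, which no solution of the previous kind can match. We avoid this by bending each end, at a much larger scale, until its limit plane contains its flux vector. The logarithms then displace the end only tangentially.

\subsection{Degenerate surfaces}
To correct $\ep X$ to a flow we must solve $Ju=f$ with controlled growth. Decaying Jacobi fields obstruct this, and we have no control over them for a general $X$. We remove them by adding ends, since a decaying Jacobi field has to vanish at every end.

\section{Families of minimal surfaces}\label{sec_family}
We fix a non-flat $X$ as in \eqref{eq_weier}.

\subsection{Model pieces}
We first construct the genus zero pieces which will be attached, at $y=0$, to the ends of $X$.

\begin{lem}\label{lem_piece}
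Let $d_0,n\geq1$, let $\omega_0=y^{d_0-1}dy$, and let $\psi_0,v$ be a basis of $\bC^2$. Suppose we are given either \textup{(A)} a number $\nu>0$, or \textup{(B)} a non-zero $\sg\in\bR^3$ orthogonal to $[v]$. Then there are distinct $y_1,\dots,y_b\in\bC^*$ and a $\bC^2$-valued rational function $\Psi$, with set of poles $E_0=\{y_1,\dots,y_b,\infty\}$, such that:
\begin{enumerate}
\item $\Psi$ has no zeros and $\Psi=\psi_0+O(y^n)$ at $0$. The poles $y_j$ are double. The pole $\infty$ has order $2n+2b$ and leading coefficient proportional to $v$.
\item $\Theta(\Psi)\omega_0$ has no residues. The map $\varphi\mapsto(\Res_{y_j}d\Theta_\Psi(\varphi)\omega_0)_j\in\bC^{3b}$ is surjective on the polynomials $\varphi=\sum_{l=n}^{n+2b-1}c_ly^l$, $c_l\in\bC^2$.
\item Let $u$ be a Jacobi field for $[\Psi]$ on $\bP^1\setminus\{0\}$ which vanishes on $E_0$. In case \textup{(A)}, if $u$ has order at most $\nu$ at $0$ then $u=0$. In case \textup{(B)}, $\sg\cdot[\Psi]$ vanishes on $E_0$, and if $u$ is bounded then it is a multiple of $\sg\cdot[\Psi]$.
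\end{enumerate}
\end{lem}
\begin{proof}
In case (B) put $\nu=0$. Let $\Psi_*=\psi_0+y^nv$ and $N_*=[\Psi_*]$, which is unbranched on $\bC^*$.

\emph{Choice of the $y_j$.} We choose them so that (iii) holds for $N_*$. In case (A) this is possible by finite-dimensionality. In case (B), suppose a bounded Jacobi field vanishes on the whole curve $\{\sg\cdot N_*=0\}$. On a component of the complement, $\sg\cdot N_*$ is a Dirichlet solution of one sign, so it spans the Dirichlet kernel. By unique continuation the field is a multiple of $\sg\cdot N_*$. By finite-dimensionality, finitely many points of this curve in $\bC^*$ suffice.

\emph{Definition of $\Psi$.} Let $q=\prod(y-y_j)$, and use the coordinate $x=y^n-y_j^n$ near $y_j$. By Hermite interpolation there is a polynomial $f_0$ of degree less than $n+4b$ such that, for every $\lambda\in\bC$, the function $f=f_0/q^2+\lambda y^nq^2$ satisfies
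\[
f=1+O(y^n)\ \text{ at }0,\qquad f^2\omega_0=(x^{-4}+O(1))\,dx\ \text{ at each }y_j .
\]
Take $\lambda$ to be a non-zero regular value of $-f_0/(y^nq^4)$, so that the zeros of $f$ are simple. We put
\[
\Psi_\delta=f\Psi_*+\delta y^nq^2v,
\]
and take $\Psi=\Psi_\delta$ for a small $\delta>0$. The $\psi_0$-component of $\Psi$ is $f$, and where this vanishes the $v$-component does not. So (i) holds.

As $\Theta(\Psi_*)$ is quadratic in $x$, the form $\Theta(f\Psi_*)\omega_0$ has no residue at $y_j$. The term with $\delta$ does not change its polar part there. The residue at $\infty$ then vanishes by the residue theorem. Define $\tilde\varphi$ by $f\varphi\,\omega_0=\tilde\varphi\,x^{-2}dx$. Then
\[
\Res_{y_j}d\Theta_\Psi(\varphi)\omega_0=d\Theta_{\Psi_*(y_j)}(\tilde\varphi'(0))+d\Theta_v(\tilde\varphi(0)).
\]
The $1$-jets of $\varphi$ at the $y_j$ are arbitrary, and $\Theta(\Psi_*(y_j))^\perp+\Theta(v)^\perp=\bC^3$. This proves (ii).

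\emph{Proof of \textup{(iii)}.} Note that $[\Psi_\delta]=N_*$ on $E_0$. Put $E_1=E_0\cup\{0\}$ and fix a large $n_1$. Let $\cV_\delta$ be the real vector space of pairs $(\varphi,c)$ as in \eqref{eq_W}, for the data $(\Psi_\delta,\omega_0)$, such that $\varphi$ has poles of order at most $n_1$ in $E_1$, and $W\cdot[\Psi_\delta]$ has order at most $\nu$ at $0$ and tends to zero on $E_0$. By Lemma \ref{lem_variation}, every field in (iii) comes from $\cV_\delta$. By Remark \ref{rem_linear}, $\cV_\delta$ is defined by linear equations which are continuous in $\delta$ up to $\delta=0$. So $\dim\cV_\delta\le\dim\cV_0$ for small $\delta$.

A rational vector field $\xi$ with poles in $E_1$ gives the tangential variation $W=\Re(\Theta(\Psi_\delta)\,\omega_0(\xi))$, for which
\[
\varphi=\xi(\Psi_\delta)+\tfrac12(\mathrm{Lie}_\xi\omega_0/\omega_0)\Psi_\delta .
\]
If $\xi$ has a pole of large order $a$, the pole order of $\varphi$ exceeds that of $\Psi_\delta$ by exactly $a+1$. So for large $n_1$, these variations form a subspace $\cT_\delta\subset\cV_\delta$ whose dimension is independent of $\delta$. In case (B) we add the pair $(0,\sg)$ to $\cT_\delta$. It now suffices to show that $\cV_0=\cT_0$, since then $\cV_\delta=\cT_\delta$.

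Let $(\varphi,c)\in\cV_0$. The function $W\cdot N_*$ is smooth at the zeros of $f$, so it is a Jacobi field for $N_*$ on $\bP^1\setminus\{0\}$. By the choice of the $y_j$ it vanishes, after subtracting a multiple of $(0,\sg)$ in case (B). Thus $W=\Re(h\,\Theta(\Psi_*))$ for a smooth complex function $h$ on $\bP^1\setminus E_1$. The condition $\pa W\cdot\Theta(\Psi_*)=0$ says that $h$ is holomorphic, and it is rational by its growth. Now
\[
d\big(h\,\Theta(\Psi_*)\big)=2\pa W=f\,d\Theta_{\Psi_*}(\varphi)\,\omega_0 .
\]
At a zero of $f$, the vector $\Theta(\Psi_*)$ and its derivative are independent, so $h=h'=0$ there. As these zeros are simple, $\xi=h/(f^2\omega_0)$ has poles only in $E_1$. Therefore $(\varphi,c)\in\cT_0$.
\end{proof}

\subsection{Attaching the pieces}
Let $N_i=N(p_i)$ and $\ff_i=\Res_{p_i}\Phi\in\bR^3$. Let $I$ consist of $1$ and of those $i\geq2$ for which $\ff_1\cdot N_i$ or $\ff_i\cdot N_i$ is non-zero. We make the following choices.
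\begin{itemize}
\item Put $a_1=1$. For $i\in I\setminus\{1\}$ choose $a_i\in\{1,2\}$ so that $\sg_i:=a_i\ff_i-\ff_1$ satisfies $\sg_i\cdot N_i\neq0$.
\item For $i\in I$ choose $v_i\in\bC^2$ so that $[v_i]\neq N_i$ and $[v_i]$ is orthogonal to $\ff_1$ and $\ff_i$.
\item Choose $\nu\notin\mathbb Z$ larger than the vanishing order at $p_1$ of every non-zero element of $\ker\cJ$.
\item For $i\in I$ choose a small coordinate disc $D_i=\{|\zeta|<1\}$ about $p_i$, and a frame of $L$ near it in which $\omega=-\zeta^{-d_i-1}d\zeta$. Put $\Sigma'=\Sigma\setminus\bigcup D_i$.
\end{itemize}
Let $L_0=L\big(n_0\sum_{i\in I}p_i-\sum_{i\notin I}(d_i+1)p_i\big)$. We take $n_0$ so large that $H^1(L_0)=0$ and the period map
\begin{equation}\label{eq_period}
H^0(L_0\oplus L_0)\to H^1(\Sigma';\bC^3),\qquad\varphi\mapsto[d\Theta_\psi(\varphi)\omega],
\end{equation}
is surjective. To see that this is possible, retract $\Sigma'$ onto a bouquet of smooth loops $\gamma_l$ avoiding the $p_i$. Suppose that $\sum_l e_l\cdot\int_{\gamma_l}d\Theta_\psi(\varphi)\omega=0$ for all $n_0$ and all $\varphi$, where $e_l\in\bC^3$. By the Runge--Mergelyan theorem \cite[Chapter 1]{AFL21}, these $\varphi$ are uniformly dense in the continuous sections over the bouquet. So $e_l$ is proportional to $\Theta(\psi)$ along $\gamma_l$, and $e_l=0$ because $X$ is not flat.

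Put $n=2n_0+1$. For $i\in I$, let $\Psi_i$ be given by Lemma \ref{lem_piece} for $d_i,n,\psi(p_i),v_i$. We use case (A) for $i=1$, and case (B) with $\sg=\sg_i$ otherwise. On $D_i$ we write $y=s^{a_i}/\zeta$, so that $\omega=s^{-a_id_i}\omega_0$.

\begin{prop}\label{prop_family}
For small $s>0$ there are complete minimal immersions $Y_s$ of finite total curvature, defined on $\Sigma$ minus a finite set $E=E_s$, such that:
\begin{enumerate}
\item $Y_s+\ff_1\log s\to X$ in $C^\infty_{\rm loc}$, and $\max|A_{Y_s}|\to\max|A_X|$.
\item $E$ consists of the $p_i$ and of the points $y=y_j$ in each $D_i$. The limit planes $\Pi_e$ and multiplicities $d_e$ are independent of $s$. If the $d_i$ are odd, so are the $d_e$.
\end{enumerate}
\end{prop}
\begin{proof}
We allow $s$ to be complex. Let $R_i(y)=\Psi_i(y)-\psi(p_i)+\sum_lc_{il}y^l$, with parameters $c=(c_{il})$ as in Lemma \ref{lem_piece}(ii). Near $\pa D_i$ we have $R_i=O(s^n)$. As $H^1(L_0)=0$, there is a meromorphic section $R$ of $L\oplus L$ such that $R$ on $\Sigma'$, and $R-R_i$ on $D_i$, are holomorphic sections of $L_0\oplus L_0$ of size $O(s^n)$. We can take it to depend holomorphically on $(s,c)$. For $\varphi\in H^0(L_0\oplus L_0)$ put
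\[
\psi_s=\psi+R+s^n\varphi,\qquad\Phi_s=\Theta(\psi_s)\omega .
\]
On $D_i$ we then have, with $h_i$ holomorphic in $(\zeta,s,c,\varphi)$,
\begin{equation}\label{eq_psis}
\psi_s=\Psi_i(y)+\textstyle\sum_lc_{il}y^l+(\psi(\zeta)-\psi(p_i))+s\,y^{n_0}h_i .
\end{equation}
We impose the equations
\[
s^{-n}[\Phi_s-\Phi]=0\ \text{ in }H^1(\Sigma';\bC^3),\qquad\Res_{y_j}\Theta(\psi_s)\omega_0=0\ \text{ in each }D_i .
\]
Both are holomorphic across $s=0$. At $s=0$, the first is affine and surjective in $\varphi$ by \eqref{eq_period}. The second is independent of $\varphi$, and it vanishes and is submersive at $c=0$. So the implicit function theorem gives a holomorphic solution $(c(s),\varphi(s))$ with $c(0)=0$.

We have $|\Psi_i|\geq C^{-1}(1+|y|)^{2n+2b}$. So for $|\zeta|\le\eta$ and $\eta,s$ small, the first term of \eqref{eq_psis} dominates the others. Elsewhere $\psi_s\to\psi$. Thus $|\psi_s|$ is bounded below, and the poles of $\psi_s$ have the same orders and leading coefficients as those of $\Psi_i$. The form $\Phi_s$ has no real periods. Its residue is $\ff_i$ at $p_i$ and zero at the new ends. For a base point $p_*$ we define
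\[
Y_s=X(p_*)-\ff_1\log s+\Re\int_{p_*}\Phi_s .
\]
Then (ii) and the convergence in (i) are clear. On the \emph{necks} $\cA_i(\eta)=\{|\zeta|\le\eta,\ |y|\le\eta\}$ we have $\psi_s=\psi(p_i)+O(|\zeta|+|y|)$. So, in the cylindrical metric $|d\zeta|/|\zeta|$, the Gauss map $N_s$ of $Y_s$ satisfies
\begin{equation}\label{eq_neck}
|N_s-N_i|+|dN_s|\le C(|\zeta|+|y|)\quad\text{on }\cA_i(\eta).
\end{equation}
On $\{|y|\geq\eta\}$ we have $N_s\to[\Psi_i]$ smoothly. As $|\Phi_s|\geq C^{-1}|\zeta|^{-d_i}$ in the same metric, we get $|A_{Y_s}|\le C|\zeta|$ on $D_i$. This gives the rest of (i).
\end{proof}

\subsection{A-priori estimate}
Let $\cJ_s$ be the operator $\cJ$ for $Y_s$.

\begin{prop}\label{prop_pin}
For small $s$ and all $u\in C^2(\Sigma)$,
\[
\sup|u|\le s^{-\nu-1}\Big(\sup|\cJ_su|+\max_{E}|u|\Big).
\]
\end{prop}
\begin{proof}
Otherwise, along a sequence $s\to0$, there are functions $u$ with $\sup|u|=1$ and $\sup|\cJ_su|+\max_E|u|\le s^{\nu+1}$. Along a subsequence, $u$ converges away from the $p_i$, $i\in I$, to some $u_0\in\ker\cJ$. In the coordinate $y$ on $D_i$, it converges away from $y=0$ to a bounded Jacobi field $u_i$ for $[\Psi_i]$ which vanishes at the poles of $\Psi_i$. By Lemma \ref{lem_piece}(iii), $u_1=0$, and $u_i=\lambda_i\,\sg_i\cdot[\Psi_i]$ for $i\neq1$.

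\emph{We show that $u_0=0$.} Fix a small $\eta$, and let $B_s$ be the supremum of $|u|$ over $\{|y|\geq\eta/4\}\subset D_1$. We apply \eqref{eq_cyl} to $u$, cut off at the two ends of $\cA_1(\eta)$, and absorb the potential using \eqref{eq_neck}. This gives
\[
\sup_{\cA_1(\eta)}|\zeta|^{-\nu}|u|\le C(1+s^{-\nu}B_s).
\]
If $u_0\neq0$, the left side tends to infinity by the choice of $\nu$. Then $s^{-\nu}B_s\to\infty$, and $|u|\le CB_s|y|^{-\nu}$ on the neck. So $u/B_s$ subconverges to a non-zero Jacobi field for $[\Psi_1]$, of order at most $\nu$ at $0$, which vanishes at the poles. This contradicts Lemma \ref{lem_piece}(iii).

\emph{We show that $\lambda_i=0$.} Write $\zeta=e^{\tau+i\theta}$ and $v=\sg_i\cdot N_s$, so that $\cJ_sv=0$. Green's identity on the disc $\{|\zeta|\le e^\tau\}$ gives $\oint(v\pa_\tau u-u\pa_\tau v)\,d\theta=O(s^{\nu+1})$. On the neck, $u$ is bounded in $C^1$. So \eqref{eq_neck} and $\sg_i\cdot N_i\neq0$ give
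\[
\Big|\pa_\tau\oint u\,d\theta\Big|\le C(|\zeta|+|y|+s^{\nu+1}).
\]
We integrate over $\cA_i(\eta')$, and let $s\to0$ and then $\eta'\to0$. This gives $\lambda_i\,\sg_i\cdot N_i=u_0(p_i)=0$.

Thus $u\to0$ outside the necks. On the necks, $1-|\zeta|-|y|$ is a positive supersolution by \eqref{eq_neck}, with defect at least $\frac12(|\zeta|+|y|)$. So $u\to0$ there too by the maximum principle, which is a contradiction.
\end{proof}

\subsection{Asymptotics of the ends}
Let $d$ be a common multiple of the $d_e$, and put $\kappa=1/(2d)$. \textbf{From now on we write $Y_s$ for the previous $Y_{s^d}$.} This only changes the exponents above. On the end $e$, let $x=re^{i\theta}\in\cC_e$ be the projection to $\Pi_e$. The $O$-terms in this subsection remain valid after applying any fixed number of derivatives $r\nabla$ and $\pa_s$.

\begin{prop}\label{prop_ends}
The end $e$ contains the graph over $\{r\geq s^{-C}\}\subset\cC_e$ of a function
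\begin{equation}\label{eq_ends}
w=\sum_{j=1}^dw_j+O(s^{-C}r^{-\kappa}).
\end{equation}
Here $w_j$ is $r^{1-j/d}$ times a trigonometric polynomial in $\theta/d_e$ whose coefficients are meromorphic at $s=0$. On the \emph{core}, i.e.\ the complement of these graphs, $|dY_s|_\Sigma$ is bounded below, and $Y_s$ and its derivatives on $\Sigma$ and in $s$ are $O(s^{-C})$.
\end{prop}
\begin{proof}
Near $p_i$, the form $\Phi_s$ is a holomorphic function of $(\zeta,s)$ divided by a product of factors $\zeta-\zeta_e$, where $\zeta_e$ is the position of the end $e$. By partial fractions,
\[
Y_s=\Re G(\zeta,s)+\ff_i\log|\zeta|-\ff_1\log s^d,
\]
where $G$ is meromorphic with poles only at the ends and along $s=0$. At $p_i$, both $\ff_i$ and $\ff_1$ lie in the limit plane, by the choice of $v_i$ or the definition of $I$. Near a new end in $D_i$, the last two terms are $(a_i\ff_i-\ff_1)\log s^d-\ff_i\log|y|$. Here $a_i\ff_i-\ff_1$ is zero or equal to $\sg_i$, so it lies in the limit plane, and $\log|y|$ is harmonic near $y_j$. Thus \emph{no logarithm appears in the height function of any end}.

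Let $\xi$ be $s^{-l}(\zeta-\zeta_e)$ times a suitable non-vanishing holomorphic function of $s$, with $l$ large. We identify $\bR^3=\Pi_e\times\bR=\bC\times\bR$. Then for some integer $a$,
\[
s^aY_s=(\xi^{-d_e},0)+\Re\big(\xi^{1-d_e}G_1(\xi,s)\big)+s^a(c_1\log|\xi|+c_2\log s,\,0),
\]
with $G_1$ holomorphic near $(0,0)$. Put $\xi'=(s^ax)^{-1/d_e}$. Since we replaced $s$ by $s^d$, the integer $a$ is divisible by $d_e$. Solving for $\xi$ by iteration, for $|\xi'|$ small, gives
\[
\xi=\xi'\Big(1+\sum_{j=1}^{d_e-1}Q_j+O\big(|\xi'|^{d_e}(|\log|\xi'||+|\log s|)\big)\Big).
\]
Here $Q_j$ is a Laurent polynomial in $\xi',\bar\xi'$, homogeneous of degree $j$, with coefficients analytic in $s$. Substituting into the third component gives \eqref{eq_ends}. The core has distance at least $s^C$ from $E$ in $\Sigma$, so the last claim follows from the form of $\Phi_s$.
\end{proof}

In dimension two the ends also interact through logarithmically growing Jacobi fields. We need this interaction to be weak when the surface is scaled down.

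\begin{prop}\label{prop_log}
Let $m$ be large, $\ep=s^m$, and $s$ small depending on $m$. For each $c\in\bR^E$ there is a Jacobi field $Z_c$ on $\ep Y_s$, linear in $c$, such that on the end $e$,
\[
Z_c=(M(s)c)_e\log r+c_e+O\big(s^{-C}(\ep/r)^\kappa|c|\big),\qquad|M|+s|M'|\le\frac C{m|\log s|}.
\]
In the unit ball, $\sigma^j\nabla^jZ_c$ for $j\le2$ and $\pa_sZ_c$ are bounded by $C's^{-C}|c|$.
\end{prop}
\begin{proof}
A Jacobi field of logarithmic growth on $Y_s$ equals $\alpha_e\log r+\beta_e+o(1)$ on the end $e$. Let $\cL_s$ be the space of pairs $(\alpha,\beta)$ which occur, and put $\langle\alpha,\beta\rangle=\sum d_e\alpha_e\beta_e$. By Proposition \ref{prop_pin}, the pair determines the field. A vector $\alpha$ occurs if and only if it is orthogonal to the values of $\ker\cJ_s$ on $E$. So $\dim\cL_s=|E|$. By Green's identity, $\langle\alpha,\beta'\rangle=\langle\alpha',\beta\rangle$ on $\cL_s$.

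Let $\bF$ be the field of rational functions of $\ell=|\log s|$ whose coefficients are real meromorphic germs at $s=0$. A non-zero $f\in\bF$ is asymptotic to a multiple of $s^a\ell^b$ with $a,b\in\mathbb Z$, and $sf'/f\to a$.

By Lemma \ref{lem_variation} and Remark \ref{rem_linear}, our fields come from the solutions of a finite linear system for the data in \eqref{eq_W}, with $\varphi\in H^0(L(n_1E))^{2}$. For large $n_1$ the group $H^1(L(n_1E))$ vanishes, so this space has a basis which is holomorphic in $s$ across $0$. The periods of the corresponding forms are meromorphic in $s$. By partial fractions, the expansions of their primitives at the ends have coefficients $f_1+f_2\log s$ with $f_1,f_2$ meromorphic. So the system, and the map to $(\alpha,\beta)$, are defined over $\bF$. Solving over $\bF$ gives, for small $s$, a basis of fields whose data $(\alpha,\beta)$ lie in $\bF$. As in Proposition \ref{prop_ends}, these fields and their derivatives are $O(s^{-C})$ on the core, and they equal $\alpha_e\log r+\beta_e+O(s^{-C}r^{-\kappa})$ on the ends. None of this involves $m$.

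The Pl\"ucker coordinates of $\{(\ell\alpha,\beta):(\alpha,\beta)\in\cL_s\}$ lie in $\bF$. So this space has a limit $\cL_0$ as $s\to0$. For $(a,\beta)\in\cL_0$, the symmetry above shows that $\langle a,\beta\rangle$ depends only on $a$. Hence $|\langle a,\beta\rangle|\le C|a|^2$, and $|\beta+ma|\geq(m-C)|a|$. So for large $m$ and small $s$, the map $(\alpha,\beta)\mapsto c=\beta+m\ell\alpha$ is bijective on $\cL_s$, and its inverse satisfies $\alpha=Mc$ with $|\ell M|\le C/m$. The entries of $\ell M$ are bounded elements of $\bF$, so $s(\ell M)'\to0$. Finally, $\alpha\log(r/\ep)+\beta=\alpha\log r+c$. The data $(\alpha,\beta)$ and their $s\pa_s$-derivatives are $O(|c|)$, so the bounds on $Z_c$ follow from those on the basis.
\end{proof}

\section{The approximate flow}\label{sec_approx}
Let $m$ be a large multiple of $d$, and put $\mu=m/d$ and $\ep=s^m$. Time is $t=-s$. For a surface with position vector $F$ we use the weights
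\[
\sigma=(\ep^2+|F|^2)^{1/2},\qquad z=(s+|F|^2)^{1/2}.
\]
On bounded sets, $z^{2m}\le C'\sigma$ and $\sigma\le z$.

\begin{defn}
We write $f\lesssim g$ if $f\le C'z^{-C}g$, where $C'$ may depend on $m$ but \textbf{the exponent $C$ does not}.
\end{defn}
We fix $m$ after all such exponents, so that a factor $z^{\mu/4}$ outweighs any of them. Sets of the form $\{r\le a\}$ are understood to contain the core, and sets $\{r\geq a\}$ to contain the cap defined below.

\subsection{Construction}
\begin{prop}\label{prop_approx}
There is a closed surface $S$ and, for small $s$, a family of immersions $F_s:S\to\bR^3$, with normal velocity $\vv$ and error $\cE=H-\vv$, such that:
\begin{enumerate}
\item $F_s=\ep Y_s$ on $\{r\le\ep^{1/2}\}$. On $\{\ep^{1/2}\le r\le2\}$, it consists of graphs over the $\cC_e$ of functions $U$ with $|U|\lesssim rz^\mu$. The rest is a static \emph{cap} outside the ball $B_2$. Away from the origin the family is smooth up to $s=0$.
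\item $\sigma|A|\lesssim1$, $\ |\vv|\lesssim\sigma$, and $\ \sigma^2|\cE|\lesssim z^{2m+\mu/2}$.
\end{enumerate}
These bounds persist under any fixed number of derivatives $\sigma\nabla$ and $\pa_t$. If the $d_i$ are odd, $S$ is diffeomorphic to $\Sigma$.
\end{prop}
\begin{proof}
A graph moves by mean curvature if
\[
(\pa_t-\Delta)U=\cN(U):=-\frac{\nabla^2U(\nabla U,\nabla U)}{1+|\nabla U|^2}.
\]
Let $\cN_j(U_\bullet)$ be the coefficient of $\lambda^j$ in $\cN(\sum_l\lambda^lU_l)$. It is a polynomial in the derivatives of $U_1,\dots,U_{j-1}$. Comparing homogeneous terms in the minimal surface equation for \eqref{eq_ends} gives $\Delta w_j+\cN_j(w_\bullet)=0$ for $j\le d$.

For large $m$, the function $\ep w_j(x/\ep)=s^{\mu j}w_j(x)$ is analytic in $s$. Let $W_j$ be its Taylor polynomial in $s$ of degree $2m$. Then $\Delta W_j+\cN_j(W_\bullet)=O(s^{2m}r^{-2})$. We look for $U_j=W_j+V_j$ with
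\begin{equation}\label{eq_hier}
(\pa_t-\Delta)V_j=g_j:=-\pa_tW_j+\cN_j(U_\bullet)-\cN_j(W_\bullet).
\end{equation}
We require $V_j$ to be a finite sum of terms
\begin{equation}\label{eq_terms}
a(s)\,r^{1-j/d+2l}(\log r)^be^{in\theta/d_e},\qquad a\text{ a polynomial},\quad a=O(s^{\mu j-l-C}),
\end{equation}
with $l\geq1$. If this holds for smaller indices, then $g_j$ is such a sum with $l\geq0$. On the span of the functions $r^\gamma(\log r)^be^{in\theta/d_e}$, the Laplacian has a right inverse which raises $\gamma$ by $2$. We put
\[
V_j=-\sum_{i\geq0}(\Delta^{-1}\pa_t)^i\Delta^{-1}g_j .
\]
The sum is finite since $g_j$ is polynomial in $s$. It solves \eqref{eq_hier} and has the form \eqref{eq_terms}.

Let $q=z^{2\mu}r^{-1/d}$. On $\{r\geq\ep^{1/2}\}$ we have $z^m\le C'r$, so $q\le C'z^\mu$. By \eqref{eq_terms}, $|W_j|\lesssim rq^j$ and $|V_j|\lesssim r^2q^j$, where one power of $r$ has absorbed the logarithms. So $U=\sum_{j\le d}U_j$ satisfies $|U|\lesssim rz^\mu$, and by Taylor's theorem
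\[
r^2|(\pa_t-\Delta)U-\cN(U)|\lesssim rq^{d+1}+s^{2m}\lesssim z^{2m+\mu}.
\]
On $\{\ep^{1/2}\le r\le2\ep^{1/2}\}$, where $z^2$ is comparable to $s$, we have
\[
|U-\ep w(x/\ep)|\lesssim\ep(\ep/r)^\kappa+r^2q+s^{2m}\lesssim z^{2m+\mu/2}.
\]
We interpolate between the two graphs on this annulus, and cut $U$ off to zero on $\{1\le r\le2\}$. By Proposition \ref{prop_ends}, the minimal surfaces $\ep Y_s$ have $\sigma|A|\lesssim1$ and $|\vv|\lesssim\sigma$. So $\sigma^2|\cE|\lesssim\ep^{3/2}$ on $\{r\le\ep^{1/2}\}$. This proves the bounds, and the same arguments apply to derivatives.

For the cap, take one surface of the family and translate it off the origin. Cut off its graph functions, so that it equals $\bigsqcup\cC_e$ near infinity, and invert it in a large sphere about the origin. The result agrees with $\bigsqcup\cC_e$ in $B_3$, and its part outside $B_2$ is a compact immersed cap. If the $d_e$ are odd, we instead apply this to each end separately, using the surface with $\psi=(1,\zeta^{(d_e-1)/2})$ and $\omega=d\zeta$ on $\bC$, rotated to have limit plane $\Pi_e$. The cap is then a union of discs.
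\end{proof}

\subsection{Weighted Sobolev spaces}
Let $\pa_t$ denote the time derivative along normal trajectories. The linearised flow is $P=\pa_t-J$. We put
\[
\fD u=|u|+\sigma|\nabla u|+\sigma^2|\nabla^2u|+\sigma^2|\pa_tu|,\qquad\|f\|_K=\|z^{-K}f\|_{L^m(dV\,dt)} .
\]
By Proposition \ref{prop_approx}, the flow has bounded geometry on parabolic cylinders of radius $\varrho=z^C\sigma/C'$. The choice of $m$ as the integrability exponent ensures that $\varrho^{-4/m}\lesssim1$. So the Sobolev inequality on these cylinders gives
\begin{equation}\label{eq_sob}
|u|+\sigma|\nabla u|\lesssim z^K\|\fD u\|_K .
\end{equation}
Similarly, the interior estimate bounds $\fD u$ in $L^m$ on a cylinder, in the sense of $\lesssim$, by $\sigma^2Pu$ and $u$ in $L^m$ on the doubled cylinder. These bounds can be summed over a cover with bounded overlap. Finally, if $P_\cC$ is the heat operator of the cones $\cC_e$, then
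\begin{equation}\label{eq_flat}
\sigma^2|(P-P_\cC)u|\lesssim z^\mu\fD u\quad\text{on }\{\ep^{1/2}\le r\le2\}.
\end{equation}

\section{Analysis of model problems}\label{sec_models}
We will solve $Pu=f$ with rapid decay at the singular point. We impose no initial condition, and we allow the loss of a fixed power of $z$. Until \S\ref{subsec_global}, norms on the approximate flow are taken over $\{z<\delta_0\}$, with $\delta_0$ small depending on $m$, and $f$ is extended by zero.

\subsection{Analysis near the core}
The first lemma is a quantitative bound for $(i\xi-J)^{-1}$ with $|\xi|=R^{-2}$.

\begin{lem}\label{lem_resolvent}
For all $R>0$ and all $u$ in the $L^2$-domain of $J$ on $Y_s$,
\[
\sup|u|\le s^{-C}(1+|\log R|)\big(R\|Ju\|_{L^2}+R^{-1}\|u\|_{L^2}\big).
\]
\end{lem}
\begin{proof}
We may assume $u\in C^\infty_0$. Let $B$ be the last bracket. Choose $R_0=s^{-C}$ so large that the core lies in $B_{R_0}$, and the graphs have slope at most $1$ and $r|A|\le1$ on $\{r\geq R_0/4\}$. For $R\le R_0$, the claim follows from local elliptic estimates at scale $\min(R,1)$, since $|A|$ is bounded.

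Let $R>R_0$. Local estimates at scale $R$ give $|u|\le CB$ on $\{r\geq R\}$, and $\|\nabla u\|_{L^2}\le CB$ on $\{R\le r\le2R\}$. Let $\chi$ be a cutoff equal to $1$ on $\{r\le R\}$ and supported in $\{r\le2R\}$. Then $h=J(\chi u)$ has $\|h\|_{L^2}\le CB/R$. Solve $(\Delta_\Sigma-1)u'=\cJ_s(\chi u)$ on $\Sigma$. The Green's function gives
\[
|u'(x)|\le C\int\big(1+|\log\operatorname{dist}_\Sigma(x,\cdot)|\big)|h|\,dV\le CB\log R .
\]
For the second inequality we use Cauchy--Schwarz, noting that the support of $\chi$ has area at most $CR^2$ and that $dV\le R^CdV_\Sigma$ on it. Now $\cJ_s(\chi u-u')=-(1+|dN_s|^2_\Sigma)u'$, where $|dN_s|_\Sigma\le s^{-C}$. Also $\chi u$ vanishes on $E$. So Proposition \ref{prop_pin} applied to $\chi u-u'$ proves the claim.
\end{proof}

\begin{lem}\label{lem_frozen}
Fix $s$ and an interval $I$ of length at most $1$. On the static surface $\ep Y_s$ there is a linear operator $G_s$, acting on functions $f$ supported in $\{\sigma\le1\}\times I$, such that $(\pa_t-J)G_sf=f$ and
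\[
\sup_{t\in I}|G_sf|\le C's^{-C}\|\sigma^2f\|_{L^m}.
\]
Moreover, $G_s(\pa_t-J)u=u$ for smooth $u$ supported in this set.
\end{lem}
\begin{proof}
Put $g(\tau)=e^{\tau J}\mathbf 1_{J\le0}$ for $\tau>0$, and $g(\tau)=-e^{\tau J}\mathbf 1_{J>0}$ for $\tau<0$. Define $G_sf(t)=\int g(t-t')f(t')\,dt'$. The two identities follow from the spectral theorem.

On $L^2$ we have $\|g(\tau)\|\le1$ and $\|Jg(\tau)\|\le|\tau|^{-1}$. Let $\Lambda=1+|\log\ep|+|\log|\tau||$. We claim that
\[
\|g(\tau)\|_{L^a\to L^\infty}\le s^{-C}\Lambda^2|\tau|^{-1/a},\qquad1\le a\le2 .
\]
For $a=2$ this is Lemma \ref{lem_resolvent}, rescaled, with $\ep R=|\tau|^{1/2}$. For $a=1$ it follows by duality from $g(\tau)=\pm g(\tau/2)^2$. The other cases follow by interpolation. Take $1/a=1-2/m$. By H\"older's inequality and quadratic area growth,
\[
\|f(t)\|_{L^a}\le\|\sigma^{-2}\|_{L^{m/(m-3)}}\|\sigma^2f(t)\|_{L^m}\le C's^{-6}\|\sigma^2f(t)\|_{L^m}.
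\]
The norm of $\Lambda^2|\tau|^{-1/a}$ in $L^{m/(m-1)}([-1,1])$ is at most $C'|\log s|^2$. So H\"older's inequality in time completes the proof.
\end{proof}

The next proposition reduces the problem to data $f_2$ which are controlled without the factor $\sigma^2$.

\begin{prop}\label{prop_inner}
There is a constant $C_1$ such that, for large $m$ and $K\in[m,3m]$, there is a linear map $f\mapsto(u,f_1,f_2)$ with $Pu=f+f_1+f_2$ and
\[
\|\fD u\|_{K-C_1}+\|\sigma^2f_1\|_{K+1}+\|f_2\|_{K-C_1}\le C'\|\sigma^2f\|_K .
\]
\end{prop}
\begin{proof}
Let $p$ be a large constant. Divide the $s$-axis into intervals $I_l\ni s_l$ of length comparable to $\rho_l^2$, where $\rho_l=s_l^p$. Let $f^l$ be the restriction of $f$ to $\{\sigma\le\rho_l\}\times I_l$. The remainder $f-\sum f^l$ is supported where $z^{2p}\le C'\sigma$, so we can put it into $f_2$.

For $s\in5I_l$, we identify the region $\{\sigma\le4\rho_l\}$ of $F_s$ with a region of $s_l^mY_{s_l}$. To do so, we pass from $F_s$ to $\ep Y_s$ using graph coordinates, and then follow the normal trajectories of the family $\ep Y_s$. Let $P_l$ be the operator $\pa_t-J$ of the static surface $s_l^mY_{s_l}$. The two metrics, their scaled derivatives and the scaled potentials differ by $\lesssim\rho_l^2+z^\mu$. The two time derivatives differ by a vector field of size $\lesssim\sigma$. So for large $m$,
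\begin{equation}\label{eq_freeze}
\sigma^2|(P-P_l)u|\lesssim\rho_l^2\,\fD u,
\end{equation}
with an exponent independent of $p$.

Let $u^l=G_{s_l}f^l$. By Lemma \ref{lem_frozen} and the interior estimate, $\|\fD u^l\|_{L^m}\le C's_l^{-C}\|\sigma^2f^l\|_{L^m}$ on $\{\sigma\le3\rho_l\}\times3I_l$, again with $C$ independent of $p$. Let $\chi_l$ be a cutoff supported in this set and equal to $1$ on $\{\sigma\le2\rho_l\}\times I_l$. Then
\[
P(\chi_lu^l)=f^l+\chi_l(P-P_l)u^l+[P,\chi_l]u^l,\qquad|[P,\chi_l]u^l|\lesssim\rho_l^{-2}\fD u^l .
\]
We put $u=\sum\chi_lu^l$. For $p$ large, the second terms go into $f_1$ by \eqref{eq_freeze}. The third terms go into $f_2$. The intervals $3I_l$ have bounded overlap, so the estimates can be summed.
\end{proof}

\subsection{Analysis on the cone}
In the next two lemmas we work on $\cC_e$, with $z=(s+r^2)^{1/2}\le1$.

\begin{lem}\label{lem_cone}
There is a $\vartheta=\vartheta(d)\in(0,1)$ with the following property. If $K\geq2$ and $\|f\|_K\le1$, there is a solution of $P_\cC v=f$, linear in $f$, such that $|v|\le C'z^{K-1}$ and
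\[
|v(x,s)-v(0,s')|\le C'z^{K-2}(r+|s-s'|^{1/2})^\vartheta\qquad\text{for }r^2,|s-s'|\le s/2 .
\]
\end{lem}
\begin{proof}
Let $f_j$ be the restriction of $f$ to $\{2^{-j-1}<z\le2^{-j}\}$, and let $v_j$ be its forward Duhamel integral. The Gaussian bounds give $|v_j|\le C'2^{-jK}$. In a parabolic neighbourhood of $(x,t)=(0,0)$ of radius $2^{-j-2}$, the function $v_j$ is a weak solution of the heat equation, and so are its time derivatives. In the coordinate $\xi=x^{1/d_e}$ the equation reads
\[
\Delta_\xi v_j=d_e^2|\xi|^{2d_e-2}\pa_tv_j .
\]
So $v_j$ is smooth in $(\xi,t)$ there, with scale-invariant bounds. Give $\xi$ weight $1/d_e$ and $t$ weight $2$, and let $h_j$ be the part of the Taylor series of $v_j$ of weighted degree less than $K-1$. The equation is homogeneous for these weights, so $h_j$ solves it. We have
\[
|v_j-h_j|\le C'2^{-jK}(2^jz)^{K-1}=C'2^{-j}z^{K-1}.
\]
This holds by Taylor's theorem for $z\le2^{-j-3}$, and for each of the two terms separately otherwise. So $v=\sum(v_j-h_j)$ converges. The last claim is the De Giorgi--Nash estimate at scale $z$.
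\end{proof}

For functions of $s$ we use the norm $|\alpha|_\lambda=\sup s^{-\lambda}(|\alpha|+s|\alpha'|)$.

\begin{lem}\label{lem_source}
Let $\lambda>1$ be a non-integer, $p\geq2$, and $\rho=s^p$. Let $\alpha$ be supported in $\{s\le1\}$, with $|\alpha|_\lambda\le1$. Then there is a radial solution $\Gamma\alpha$ of the heat equation on $\{r>0\}$, linear in $\alpha$, with $|\Gamma\alpha|\le C'z^{2\lambda}(1+\log(z/r))$. For small $s$ and $r\le4\rho$,
\[
\Gamma\alpha=\alpha(s)\log r+\cK\alpha(s)+O(s^{\lambda-1}\rho),\qquad|\cK\alpha|+s|(\cK\alpha)'|\le(p|\log s|+C')s^\lambda .
\]
Here $\cK$ is linear, and $C'$ and the $O$-term depend on $\lambda$ and $p$.
\end{lem}
\begin{proof}
Let $\mathsf k(r,\tau)=(2\tau)^{-1}e^{-r^2/4\tau}\mathbf 1_{\tau>0}$ and $n=\lceil\lambda\rceil$. Let $T(r,s,s')$ be the Taylor polynomial of $\mathsf k(r,s'-s)$ in $(r^2,s)$ of degree $n-1$. It solves the heat equation. Put
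\[
\Gamma\alpha=\int_0^\infty\alpha(s')\big[T(r,s,s')-\mathsf k(r,s'-s)\big]ds' .
\]
For $s'\geq4z^2$ the bracket is $O(z^{2n}/s'^{\,n+1})$, and for $s'\le4z^2$ we have $T=O(z^{2n-2}/s'^{\,n})$. This gives the first bound.

Let $r\le4\rho$. In the integral of $\mathsf k$ over $0<s'-s<\rho$ we replace $\alpha(s')$ by $\alpha(s)$. In all the other terms we put $r=0$. The total error is $O(s^{\lambda-1}\rho)$. We have $\int_0^\rho\mathsf k\,d\tau=\frac12(\log(4\rho/r^2)-\gamma)+O(\rho)$, for $\gamma$ Euler's constant. So the expansion holds with
\[
\cK\alpha(s)=\tfrac12(\gamma-\log4\rho)\alpha(s)+\frac12\int_0^\infty\alpha(sy)\Big[\sum_{j=0}^{n-1}y^{-1-j}-\frac{\mathbf 1_{y>1+\rho/s}}{y-1}\Big]dy .
\]
The integral converges as $n-1<\lambda<n$. Each of the two terms is at most $\frac12p|\log s|\,|\alpha(s)|+C's^\lambda$. The operator $s\pa_s$ commutes with $\cK$, up to terms $O(s^\lambda)$ from the derivative of $\rho$. The bound on $\cK$ follows by applying the same kernel estimate to $|\alpha|+s|\alpha'|$.
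\end{proof}

\begin{prop}\label{prop_outer}
For every $B>0$ there is a $C=C(B)$ such that, for large $m$ and $K\in[m,3m]$, there is a linear map $f\mapsto u$ with
\[
\|\fD u\|_{K-C}+\|\sigma^2(Pu-f)\|_{K+B}\le C'\|f\|_K .
\]
\end{prop}
\begin{proof}
Let $\|f\|_K=1$. We take $p$ large depending on $B$, then $m$ large depending on $p$, and we put $\rho=s^p$. The exponents implicit in $\lesssim$ will be independent of $p$. We transfer $f\mathbf 1_{r\geq\ep^{1/2}}$ to the cones, and let $v$ be given by Lemma \ref{lem_cone}. Let $c^0(s)\in\bR^E$ be the vector of values of $v$ at the vertices, mollified in time at scale $\rho^{1/4}$. Fix a non-integer $\lambda$ with $1<K/2-p/4-\lambda<2$. Then
\[
|c^0|_\lambda\le C',\qquad|v-c^0_e|\lesssim z^K\rho^{\vartheta/8}\quad\text{on }\{r\le4\rho\}\subset\cC_e .
\]
Let $\chi(s)$ be a cutoff equal to $1$ for $s\le16\delta_0^2$, supported in $s\le32\delta_0^2$, with $s|\chi'|\le C$. We solve
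\[
\alpha=\chi M(c^0+\cK\alpha)
\]
for $\alpha$ with values in $\bR^E$. By Proposition \ref{prop_log} and Lemma \ref{lem_source}, the operator $\chi M\cK$ has norm at most $Cp/m<1/2$ for $|\cdot|_\lambda$, when $\delta_0$ is small. So there is a solution with $|\alpha|_\lambda\le C'$.

Let $Z=Z_{c(s)}$ with $c=c^0+\cK\alpha$. We transfer it from $\ep Y_s$ to $F_s$ on $\{r\le4\rho\}$, using graph coordinates. As $Z$ is a Jacobi field of $\ep Y_s$ at each time, we have there
\[
\fD Z\lesssim s^\lambda,\qquad\sigma^2|PZ|\lesssim s^\lambda(\rho^2+z^\mu)\lesssim z^K\rho .
\]
Let $D=v+\Gamma\alpha-Z$ on $\{\rho/2\le r\le4\rho\}$. Since $\alpha=Mc$ where $\chi=1$, the logarithmic and constant terms cancel, and
\[
|D|\lesssim z^K\rho^{\vartheta/8}+s^{\lambda}\rho+s^\lambda(\ep/\rho)^\kappa\lesssim z^K\rho^{\vartheta/8}.
\]
Also $r^2|P_\cC D|\lesssim\rho^2|f|+z^K\rho$. Define
\[
u=\chi_\rho Z+(1-\chi_\rho)(v+\Gamma\alpha),
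\]
where $\chi_\rho$ cuts off between $r=\rho$ and $r=2\rho$. The interior estimate gives $\|\fD u\|_{K-C}\le C'$, with $C$ depending on $p$. We have
\[
Pu-f=\chi_\rho(PZ-f)-[P,\chi_\rho]D+(1-\chi_\rho)(P-P_\cC)(v+\Gamma\alpha).
\]
After multiplication by $\sigma^2$, the first two terms gain a factor $\rho^{\vartheta/8}$ over the weight $z^K$, by the bounds above and the interior estimate for $D$. This suffices for $p$ large. The third term gains $z^\mu$ by \eqref{eq_flat}, which suffices for $m$ large.
\end{proof}

\subsection{Global mapping properties}\label{subsec_global}
\begin{theorem}\label{thm_linear}
There is a constant $C$ with the following property. For large $m$ and $K=2m+\mu/4$, there are $s_1>0$ and a linear operator $G$ on functions on $S\times\{0<s<s_1\}$, such that
\[
PGf=f,\qquad\|\fD Gf\|_{K-C}\le C'\|\sigma^2f\|_K .
\]
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop_inner} to $f$. Then apply Proposition \ref{prop_outer} to $f_2$, with weight $K-C_1$ and $B=C_1+1$. The difference $G_1f$ of the two solutions satisfies
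\[
\|\fD G_1f\|_{K-C}+\|\sigma^2(PG_1f-f)\|_{K+1}\le C'\|\sigma^2f\|_K .
\]
So on $\{z<\delta\}$, the operator $PG_1-1$ has norm at most $C'\delta$ for $\|\sigma^2\cdot\|_K$. For small $\delta$, a Neumann series gives a right inverse $G_2$ on this region.

Let $s_1\ll\delta^2$. Let $\chi_1$ equal $1$ on $\{r\le\delta/4\}$ and vanish on $\{r\geq\delta/2\}$. Then $f'=f-P(\chi_1G_2f)$ is supported in $\{r\geq\delta/4\}$, and $\|f'\|_{L^m}\le C'\|\sigma^2f\|_K$. On $\{r\geq\delta/16\}$ the coefficients of $P$ are smooth up to $s=0$. We solve $Pu'=f'$ there, with zero boundary values and with $u'=0$ at $s=s_1$. With constants independent of $s_1$,
\[
\|\fD u'\|_{L^m}+s_1^{-1/2}\big\||u'|+|\nabla u'|\big\|_{L^m}\le C'\|f'\|_{L^m}.
\]
Let $\chi_2$ equal $1$ on $\{r\geq\delta/4\}$ and vanish on $\{r\le\delta/8\}$. Then $P(\chi_1G_2f+\chi_2u')-f=[P,\chi_2]u'$. This error has norm $O(s_1^{1/2})$, and a second Neumann series removes it.
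\end{proof}

\section{Realisation theorems}\label{sec_main}
\begin{theorem}\label{thm_main}
Let $X$ be a complete, oriented, non-flat minimal surface of finite total curvature immersed in $\bR^3$. There are a closed oriented surface $S$ and an integer $d\geq1$ with the following property. For every sufficiently large multiple $m$ of $d$, there is a smooth mean curvature flow of immersions $\tilde F:S\times[0,T)\to\bR^3$ such that, as $t\uparrow T$:
\begin{enumerate}
\item suitable translates of $(T-t)^{-m}\tilde F_t$ converge smoothly to $X$, in the sense of Definition \ref{defn_limit};
\item $(T-t)^m\max_S|A|\to\max_X|A|$;
\item the origin is the only singular point, and its tangent flow is a static union of planes with multiplicity;
\item the mean curvature is bounded on $S\times[0,T)$.
\end{enumerate}
If the ends of $X$ have odd multiplicity, for example if they are embedded, then $S$ has the genus of $X$.
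\end{theorem}
\begin{proof}
\emph{Existence.} We look for $\tilde F=F_s+uN$. Let $\tilde N$ and $\tilde H$ be its normal and mean curvature. Since $\pa_tN=-\nabla\vv$, the flow equation is
\[
\vv+\pa_tu+u\,\langle\nabla\vv,(1-uA)^{-1}\nabla u\rangle=\tilde H/(\tilde N\cdot N).
\]
We write it as $Pu=\cE+Q(u)$. The term $Q$ is at least quadratic in $(u,\nabla u,\nabla^2u)$ and affine in $\nabla^2u$. Put $|u|_1=|u|+\sigma|\nabla u|$. By Proposition \ref{prop_approx}(ii), if $|u|_1$ and $|u'|_1$ are at most $z^C\sigma/C'$, then
\begin{equation}\label{eq_Q}
\sigma^2|Q(u)-Q(u')|\lesssim\frac{|u|_1+|u'|_1}{\sigma}\,\fD(u-u')+\frac{|u-u'|_1}{\sigma}\,(\fD u+\fD u').
\end{equation}
Let $K$ and $G$ be as in Theorem \ref{thm_linear}. By \eqref{eq_sob} and $z^{2m}\le C'\sigma$,
\[
|Gf|_1/\sigma\lesssim z^{\mu/4}\|\sigma^2f\|_K .
\]
For large $m$, the factor $z^{\mu/4}$ absorbs the losses here, in \eqref{eq_Q}, and in Theorem \ref{thm_linear}. So on a small ball $\|\sigma^2f\|_K\le\eta$, the map $f\mapsto Q(Gf)$ is defined and has Lipschitz constant at most $C'\eta$. By Proposition \ref{prop_approx}(ii), $\|\sigma^2\cE\|_K$ is finite. So $\|\sigma^2\cE\mathbf 1_{s<s_0}\|_K\to0$ as $s_0\to0$. Therefore, for small $\eta$ and then small $s_0$, the map
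\[
f\mapsto\mathbf 1_{s<s_0}\big(\cE+Q(Gf)\big)
\]
is a contraction of the ball. Its fixed point gives a solution $u=Gf$ for $0<s<s_0$.

On each cylinder of radius $\varrho$, the gradient of $u$ is H\"older continuous as $m>4$. So we can regard the equation as a linear one with H\"older coefficients and source $\cE$. By the Schauder estimates, $u$ is smooth, and for $s\le T:=s_0/2$,
\begin{equation}\label{eq_final}
\fD u\lesssim z^K\lesssim z^{\mu/4}\sigma .
\end{equation}
We shift time so that $s=T-t$.

\emph{The blow-up.} By \eqref{eq_final}, on $\{r\le\ep^{1/2}\}$ we have $\ep|\tilde A|=|A_{Y_s}|+o(1)$, and $u/\ep\to0$ in $C^2$ on $Y_s$. Elsewhere $\ep|\tilde A|\lesssim\ep/\sigma\le\ep^{1/2}$. So Proposition \ref{prop_family}(i) gives (ii), and gives (i) in $C^2$. By (ii) and the interior estimates for mean curvature flow \cite{EH91}, all derivatives of the rescaled curvature are bounded, so the convergence is smooth.

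The bound $\sigma|\tilde A|\lesssim1$ shows that only the origin is singular. The part $\{r\le\ep^{1/2}\}$ has area $O(\ep)=o(s)$. Near the origin, the rest consists of graphs over the $\cC_e$ with slope $\lesssim z^{\mu/4}$. So the tangent flow is $\sum_ed_e\Pi_e$, which proves (iii).

\emph{The mean curvature.} We have $\tilde P\tilde H=0$, where $\tilde P$ is the linearised operator of $\tilde F$. By \eqref{eq_final}, the estimate \eqref{eq_freeze} also holds for $\tilde P$. We use $p,I_l,\rho_l,\chi_l$ as in the proof of Proposition \ref{prop_inner}, with $p$ a large constant. By Proposition \ref{prop_approx} and \eqref{eq_final}, for large $m$,
\begin{equation}\label{eq_Hout}
|\tilde H|\le C'z^{8p}\quad\text{on }\{\sigma\geq s^{2p}/4\}.
\end{equation}
Let $h_l$ be the supremum of $|\tilde H|$ over $S\times5I_l$. The Schauder estimate bounds $\fD\tilde H$ by nearby values of $|\tilde H|$, and $\sigma^2|[\tilde P,\chi_l]\tilde H|\lesssim\sigma^2\rho_l^{-2}\fD\tilde H$. Where $\sigma\le\rho_l^2$, this is $\lesssim\rho_l^2h_l$. Where $\sigma\geq\rho_l^2$, it is $\lesssim\rho_l^4$ by \eqref{eq_Hout}. Together with \eqref{eq_freeze}, this gives
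\[
\sigma^2|P_l(\chi_l\tilde H)|\lesssim\rho_l^2(1+h_l).
\]
By Lemma \ref{lem_frozen}, $\chi_l\tilde H=G_{s_l}P_l(\chi_l\tilde H)$ satisfies the same bound, with an exponent independent of $p$. So for large $p$, the function $h(s)=\max_S|\tilde H|$ satisfies
\[
h(s)\le C'+C's\sup_{s/2\le s'\le2s}h(s')
\]
for small $s$. By (ii), $h\le C's^{-m}$. Applying the last inequality $m$ times proves (iv). The claim about the genus is part of Proposition \ref{prop_approx}.
\end{proof}

The necessity of finite total curvature is essentially contained in \cite{Ilm95}, see also \cite{BN26}. We include the short argument.

\begin{theorem}\label{thm_iff}
A complete, oriented, non-flat minimal surface $X$ immersed in $\bR^3$ is a blow-up limit of a mean curvature flow of a closed oriented surface if and only if it has finite total curvature.
\end{theorem}
\begin{proof}
Sufficiency is Theorem \ref{thm_main}. Conversely, let $X$ be a blow-up limit of a flow of $S$. Its genus is at most that of $S$. By Huisken's monotonicity formula \cite{Hui90}, the area ratios of the flow are bounded by some $\Lambda$, and hence so are those of $X$. Intrinsic unit balls of a complete minimal surface have area at least $\pi$, so $X$ is proper. For a properly immersed surface with area ratios at most $\Lambda$, Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{Ilm95} gives
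\[
\int_{B_R}|A|^2\le C\Big(\int_{B_{2R}}H^2+\mathrm{genus}+\Lambda\Big),
\]
with a universal constant $C$. As $H=0$, we conclude by letting $R\to\infty$.
\end{proof}

\end{document}
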